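# Diffusion in the XXZ chain at infinite temperature: a proof of the generalised hydrodynamics formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the De Nardis–Bernard–Doyon formula for the Onsager matrix of the spin-1/2 XXZ chain with $\Delta>1$, at infinite temperature and any magnetisation. The result covers the energy, all higher local charges and, away from half filling, the spin. It rests on an exact operator identity, obtained from fusion, which writes the current of each normal mode as a conserved density, a bilinear in conservation laws, and a time derivative. We use no form factors, string hypothesis, completeness of charges or hydrodynamic assumption.

## 1 Introduction

How irreversible transport arises from unitary dynamics is a basic question of statistical mechanics, and integrable systems are among the few where a quantitative answer has been proposed. Generalised hydrodynamics (GHD) [2] predicts their Drude weights and, through the work of De Nardis, Bernard and Doyon [3], their Onsager matrix. The diagonal part also has a kinetic interpretation [4].

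The central conclusion of the review [1] is that diffusion in these systems comes entirely from the scattering of ballistic waves. The lower bound from quadratic charges [5–7] should thus be an equality. The supporting arguments use thermodynamic form factors, which are not rigorously defined, or fluctuating hydrodynamics [8]. Projections alone give no upper bound.

Proofs are scarce. Hard rods were treated by Spohn [9], and diffusive fluctuations in the classical Toda lattice by Aggarwal and Nicoletti [10]. For the XXZ chain with $\Delta>1$ at half filling, Takasan [11] recently bounded the second moment of the spin correlation between $ct$ and $Ct\log^2(2t)$. We have found no earlier proof that the coefficients considered below are finite. We show that they exist and equal the GHD prediction. There are two ideas.

*Euler scale:* Holes and available states of a given rapidity move with the same velocity. We turn this statement into an identity between quasi-local operators. Its linear part diagonalises the flux Jacobian.

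*Diffusive scale:* The rest of the identity is exactly bilinear in conservation laws. Its Green–Kubo integral can therefore be computed from the Euler scale alone.

Several ingredients are known. The quasi-local charges and their relation to string densities come from [12,13], and densities built by differentiating one Lax operator from [14]. The bilinear we use is the lattice $T\bar T$ operator [15], recently studied as a closed two-form in [16]. Bounding it through a truncated bilocal operator is close to an argument in [11]. Our string operator is modelled on the nonlocal currents of [17].

### 1.1 Content

Sec. 2 states the theorem. Sec. 3 computes the Green–Kubo integral of a bilinear without using integrability. Sec. 4 derives the operator identity. The Euler and diffusive scales are treated in secs. 5 and 6, and sec. 7 gives applications.

## 2 Transport coefficients of the XXZ chain

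Let $\Delta=\cosh\eta>1$, $q=e^{-\eta}$, $\kappa=\frac12\sinh\eta$, and $H=\sum_xH_x$ with
$$H_x=S^1_{x-1}S^1_x+S^2_{x-1}S^2_x+\Delta S^3_{x-1}S^3_x+\kappa(S^3_{x-1}-S^3_x).$$
The last term telescopes. The state $\omega$ is the product state with one-site density matrix proportional to $e^{2\mu S^3}$. By spin reversal we take $\mu\ge0$.

Write $a_x$ for the translate of $a$, $\dot a=i[H,a]$ and $\delta a=a-\omega(a)$. The inner product
$$\langle a,b\rangle=\sum_x\omega(\delta a_x^\dagger\,\delta b)$$
defines the Hilbert space $\mathcal H$ of extensive observables. Time evolution is a strongly continuous unitary group on $\mathcal H$, whose generator acts on local observables as $a\mapsto\dot a$ [18]. A density $a$ is conserved, with current $j^a$, if $\dot a=j^a-j^a_1$.

Rapidities lie in $\mathbb R/\pi\mathbb Z$, and $f(\theta)=\sum_k\hat f(k)e^{2ik\theta}$. Put $[n]=\sinh(n\mu)/\sinh\mu$ and $K_n(\theta)=\pi^{-1}\sum_kq^{n|k|}e^{2ik\theta}$. For $n\ge1$, the filling, total density, velocity and susceptibility of $n$-strings are [19]
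$$\vartheta_n=\frac1{[n+1]^2},\qquad \bar\rho^{\rm t}_n=\frac{[n+1]}{[2]}\Big(\frac{K_n}{[n]}-\frac{K_{n+2}}{[n+2]}\Big),\qquad v_n=\kappa\,\partial_\theta\log\bar\rho^{\rm t}_n,\qquad \chi_n=\vartheta_n(1-\vartheta_n)\bar\rho^{\rm t}_n .$$
We have $[n]/[n+2]\le n/(n+2)$ and $K_{n+2}/K_n\le\tanh\frac{(n+2)\eta}2/\tanh\frac{n\eta}2$. The last ratio is smaller than $(n+2)/n$ and equals $1+O(q^n)$. Hence
$$\bar\rho^{\rm t}_n\ge c/n, \tag{2.1}$$
and the velocities are uniformly bounded.

Dressing is governed by the recursion
$$y_{n+1}+y_{n-1}=\frac{2\cosh k\eta}{1-\vartheta_n}\,y_n. \tag{2.2}$$
One solution is $y_n=([n+2]q^{n|k|}-[n]q^{(n+2)|k|})/([2][n+1])\le q^{n|k|}$. Let $\tilde y_n$ be the solution with $\tilde y_0=0$ and $\tilde y_1=1$. Define
$$G_{mn}(\theta)=\frac1{\pi(1-\vartheta_n)}\sum_k\tilde y_{\min(m,n)}\,y_{\max(m,n)}\,e^{2ik\theta},\qquad T^{\rm dr}_{mn}=-G_{m+1,n}-G_{m-1,n}.$$
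This is the usual dressed scattering kernel, and (2.2) shows that it is symmetric.

The quasi-local densities $X_m(u)$, $u$ real, are constructed in sec. 4.2. The local charges have densities $Q_{k+2}=-2\pi\kappa\,\partial_u^kX_1(0)$, with $Q_2$ the energy. We also use $n_\downarrow=\frac12-S^3_0$. The dressed eigenvalues, extended by linearity, are
$$h^{\rm dr}_n(\theta)=G_{mn}(u-\theta)\ \ \text{for }X_m(u),\qquad h^{\rm dr}_n=\frac{\partial_\mu\log[n+1]}{1-\vartheta_n}\ \ \text{for }n_\downarrow. \tag{2.3}$$
In the proof all these quantities are merely explicit functions.

**Theorem.** *Let $a,b$ be finite real combinations of the densities $\partial_u^kX_m(u)$ with $k\ge1$. If $\mu>0$, allow also $k=0$ and $n_\downarrow$. Then, as $t\to\infty$,*
$$\int_0^t\!\!\int_0^t\langle j^a(s),j^b(s')\rangle\,ds\,ds'=\mathsf D_{ab}\,t^2+\mathfrak L_{ab}\,t+o(t), \tag{2.4}$$
*where $\mathsf D_{ab}=\sum_n\int\chi_nv_n^2\,h^{\rm dr}_{a,n}h^{\rm dr}_{b,n}\,d\theta$ and, with $f^a_n=h^{\rm dr}_{a,n}/\bar\rho^{\rm t}_n$,*
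$$\begin{aligned}\mathfrak L_{ab}=\frac12\sum_{n,m}\iint d\theta\,d\theta'\;&\chi_n(\theta)\chi_m(\theta')\,|v_n(\theta)-v_m(\theta')|\;T^{\rm dr}_{nm}(\theta-\theta')^2\\&\times\big(f^a_n(\theta)-f^a_m(\theta')\big)\big(f^b_n(\theta)-f^b_m(\theta')\big).\end{aligned} \tag{2.5}$$
*Both series converge absolutely.*

Equation (2.5) is the formula of [3], and also the value that [7] obtains from quadratic charges. The left side of (2.4) gives the second moment of the structure factor, so (2.4) is the Einstein relation of [1]. Equivalently, the Green–Kubo integral converges to $\mathfrak L_{ab}$ in the Cesàro sense.

## 3 The hydrodynamic perspective on bilinear operators

### 3.1 Quasi-local observables

Unless stated otherwise, operators commute with the total $S^3$. On such operators $\omega$ is a trace, so the norms $\|a\|_p=\omega(|a|^p)^{1/p}$ satisfy Hölder's inequality. We write $\|a\|$ for the operator norm.

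On an auxiliary space $W$ we extend $\omega$ by the weight $e^{2\mu S^3}$. *Rows* and *columns* are the off-diagonal blocks of operators on $\mathbb C\oplus W$, where $\mathbb C$ has weight one. For chain operators, rows and columns, $\|a\|_p\le\|a\|$.

Let $E_r$ average over the sites outside $[-r,r]$, with $E_{-1}=0$. Let $\mathfrak A$ be the completion of the local operators in the seminorms
$$|a|_p=\sum_{r\ge0}(1+r)^p\|(E_r-E_{r-1})a\|_p,\qquad p\ge4 .$$
If $a=\sum_ra^{(r)}$ with $a^{(r)}$ supported in $[-r,r]$, then $|a|_p\le C\sum_r(1+r)^{p+1}\|a^{(r)}\|_p$. Therefore products, $\partial_t$, the boost $\mathcal B=i[\sum_xxH_x,\cdot\,]$ and the map to $\mathcal H$ are continuous. Interpolating each term between $L^2$ and $L^{2p}$ gives
$$|a|_p\le C\|a\|_2^{\epsilon}\,|a|_{2p+4}^{1-\epsilon},\qquad\epsilon=1/(p-1). \tag{3.1}$$

Write $a\simeq b$ if $a-b=g-g_1$ for some $g\in\mathfrak A$. Let $E_{\ge x}$ average over the sites to the left of $x$. The *canonical density* of $a$ is
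$$\Pi a=\sum_x(E_{\ge0}-E_{\ge1})a_x .$$
Telescoping each local piece shows that $\delta a\simeq\Pi a$, with $\Pi a$ and $g$ continuous in $a$. The translates of $\Pi a$ are orthogonal, so $\|a\|_{\mathcal H}=\|\Pi a\|_2$. Two consequences follow:

- If the sums of $a_x$ over intervals are bounded in $L^2$, then $a\simeq0$.
- The centred current of a conserved density is unique and depends continuously on it.

Our operators will depend on a string length $n$. Constants $c,C$ are independent of $n$, and $N$ denotes a polynomial in $n$ which may change from line to line. In secs. 3 and 4 both are locally uniform in $\mu$.

A *smooth field* is a smooth periodic function with values in $\mathfrak A$, such that each seminorm of each derivative is polynomially bounded in $n$. A *generalised field* is a Fourier series with $|\hat a(k)|_p$ polynomially bounded in $n+|k|$. A generalised field may be multiplied by a smooth field, or integrated against a smooth function.

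**Lemma 1.** *Let $a(\theta)=\sum_ra^{(r)}(\theta)$, with $a^{(r)}$ supported in $[-r,r]$.*

*(i) If $\|\partial_\theta^ma^{(r)}\|\le C_m(1+r)^{C_m}$ for all $m$, and $\|a^{(r)}\|_2\le e^{N-r/N}$, then $a$ is a smooth field.*

*(ii) If $\|\hat a^{(r)}(k)\|\le C$ and $\|\hat a^{(r)}(k)\|_2\le e^{N+|k|-r/N}$, then $a$ is a generalised field.*

*Proof.* In (i), $\|\hat a^{(r)}(k)\|\le C_m(1+r)^{C_m}(1+|k|)^{-m}$. Use this bound for $r\le2N^2$, and $\|\cdot\|_p\le\|\cdot\|^{1-2/p}\|\cdot\|_2^{2/p}$ for larger $r$. In (ii), split the sum at $2(N+|k|)^2$ instead. ∎

### 3.2 The wedge of two conservation laws

For centred $a,b\in\mathfrak A$, and $g$ Schwartz or piecewise linear with compact support, set
$$F_\ell(a\otimes b\otimes g)=\ell^{-1/2}\sum_rg(r/\ell)\,a\,b_r .$$
On $\mathcal H\otimes\mathcal H\otimes L^2(\mathbb R)$, let $\Sigma$ exchange the first two factors and reflect $g$.

**Lemma 2.** *We have $\|\sum_rf(r)\,ab_r\|_{\mathcal H}\le C\|f\|_{\ell^2}|a|_4|b|_4$. For finite sums of product vectors,*
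$$\lim_{\ell\to\infty}\langle F_\ell(\xi),F_\ell(\xi')\rangle=\langle\xi,(1+\Sigma)\xi'\rangle. \tag{3.2}$$

*Proof.* The connected correlation of two products is a sum of two pairings and an ordered fourth cumulant. For local pieces the cumulant vanishes unless the four supports form a connected set. It is therefore absolutely summable over the three relative positions, and it contributes $O(1/\ell)$ to (3.2). Each pairing is a convolution with a summable kernel. The two pairings give the terms $1$ and $\Sigma$. ∎

For centred conserved densities with centred currents, define
$$\Omega(a,b)=j^a_1\,b-a\,j^b .$$
Put $\Omega^{(r)}=j^a_1b_r-aj^b_r$. The continuity equations give $\partial_t(ab_r)\simeq\Omega^{(r+1)}-\Omega^{(r)}$, so
$$\Omega(a,b)\simeq\frac1R\sum_{r=1}^R\Omega^{(r)}-\dot U_R,\qquad U_R=\sum_{r=0}^{R-1}\Big(1-\frac rR\Big)ab_r. \tag{3.3}$$
By Lemma 2, the average has $\mathcal H$-norm $O(R^{-1/2})$ and $\|U_R\|_{\mathcal H}=O(R^{1/2})$.

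Letting $R\to\infty$ shows that $\Omega(a,b)$ is a limit of time derivatives in $\mathcal H$. It also shows that $\omega(\Omega(a,b))=0$, which is Zamolodchikov's factorisation argument [23]. Taking $R=\lceil t\rceil$ gives, for a fixed $p$,
$$\Big\|\int_0^t\Omega(a,b)(s)\,ds\Big\|_{\mathcal H}\le C\sqrt t\,|a|_p|b|_p,\qquad t\ge1. \tag{3.4}$$
Two further consequences of the continuity equations are
$$\Omega(g-g_1,b)\simeq\partial_t(g_1b),\qquad 2\,\Omega(b,b)\simeq\partial_t\Big(\sum_{r>0}[b_r,b]-b^2\Big). \tag{3.5}$$

**Proposition 3.** *Let $\mathcal K_0$ be a space of centred conserved densities whose closure in $\mathcal H$ is $\mathcal K\cong L^2(d\chi(\lambda))$. Let $v(\lambda)$ be real and bounded. Suppose that for each $a\in\mathcal K_0$ we have $va\in\mathcal K_0$, and that $j^a-va$ is a limit of time derivatives in $\mathcal H$. Then, for centred conserved $a,b,a',b'\in\mathfrak A$ with classes in $\mathcal K$,*
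$$\lim_{t\to\infty}\frac1t\Big\langle\int_0^t\Omega(a,b),\int_0^t\Omega(a',b')\Big\rangle=\frac12\iint d\chi(\lambda)\,d\chi(\lambda')\,|v(\lambda)-v(\lambda')|\;\overline{(a\wedge b)}\,(a'\wedge b'),$$
*where $(a\wedge b)(\lambda,\lambda')=a(\lambda)b(\lambda')-a(\lambda')b(\lambda)$.*

*Proof.* First take $\xi=a\otimes b\otimes g$ with $a,b\in\mathcal K_0$ and $g$ a band-limited Schwartz function. Summation by parts gives
$$\ell\,\partial_tF_\ell(\xi)=F_\ell\big((a\otimes j^b-j^a\otimes b)\otimes g'\big)+O(1/\ell).$$
For centred $o\in\mathfrak A$,
$$F_\ell(\dot o\otimes b\otimes g')=\partial_tF_\ell(o\otimes b\otimes g')-F_\ell(o\otimes\dot b\otimes g').$$
The last term tends to zero by (3.2), because $\dot b=0$ in $\mathcal H$. The first has average $O(1/\ell)$ over times of order $\ell$. By the hypothesis and (3.2), we may thus replace $j^a$ by $va$ under such averages, and likewise for $b$.

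With $\Gamma=(v(\lambda')-v(\lambda))\partial_x$ we obtain, locally uniformly in $s$,
$$F_\ell(\xi)(s\ell)=F_\ell(\xi)+\int_0^sF_\ell(\Gamma\xi)(\sigma\ell)\,d\sigma+o(1).$$
Iterate $m$ times. The remainder is asymptotically at most $\sqrt2\,|s|^m\|\Gamma^m\xi\|/m!$, which tends to zero since $\|\Gamma^m\xi\|\le C^m$. Hence
$$\langle F_\ell(\xi'),F_\ell(\xi)(s\ell)\rangle\to\langle\xi',(1+\Sigma)e^{s\Gamma}\xi\rangle. \tag{3.6}$$
By (3.2) and density, this extends to all densities with classes in $\mathcal K$ and to all admissible $g$.

It suffices to consider integer $t$. Take $R=\varrho t$ in (3.3), with $\varrho$ an integer. The average contributes $O(\sqrt{t/\varrho})$ to the time integral. Moreover $U_R=\sqrt t\,F_t(a\otimes b\otimes g_\varrho)$, where $g_\varrho(x)=(1-x/\varrho)\mathbf 1_{[0,\varrho)}(x)$.

Apply (3.6) to $U_R(t)-U_R(0)$, noting that $\Gamma$ commutes with $\Sigma$, and then let $\varrho\to\infty$. The function $(e^\Gamma-1)g_\varrho$ converges in $L^2$ to $\Theta(x+v(\lambda')-v(\lambda))-\Theta(x)$, with $\Theta$ the step function. This limit has squared norm $|v(\lambda)-v(\lambda')|$ and changes sign under $\Sigma$. The formula follows. ∎

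## 4 Conservation laws from the Lax operator

### 4.1 Lax operators and fusion

Let $V_n$ have orthonormal basis $|l\rangle$, $0\le l\le n$, with $S^3=n/2-l$. Put $z=e^{2iu}$. The Lax operator $L^{(n)}(u)$ on $V_n\otimes\mathbb C^2$ fixes $|0,\uparrow\rangle$ and $|n,\downarrow\rangle$. On the pair $(|l,\uparrow\rangle,|l-1,\downarrow\rangle)$, $1\le l\le n$, it is
$$\frac1{1-zq^{n+1}}\begin{pmatrix}q^l-zq^{n+1-l}&z\,s_l\\ s_l&q^{n+1-l}-zq^l\end{pmatrix},\qquad s_l=\sqrt{(1-q^{2l})(1-q^{2(n+1-l)})}. \tag{4.1}$$
It satisfies $L(u)^{-1}=L(\bar u)^\dagger$. It is bounded, with each derivative, uniformly in $n$ for $|\mathrm{Im}\,u|\le3\eta/4$. Each block has determinant $\phi_{n+1}$, where
$$\phi_n=\frac{q^n-z}{1-zq^n},\qquad -i\phi_n'/\phi_n=2\pi K_n .$$
Primes denote spectral derivatives. We use three standard facts.

**(a) Sutherland's relation** [20]:
$$i[H_x,L_{x-1}L_x]=\kappa(L_{x-1}'L_x-L_{x-1}L_x').$$
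It is inherited by tensor products, scalar multiples and constant subquotients. With $A_x=iH_x-L_{x-1}^{-1}iH_xL_{x-1}+\kappa L_{x-1}^{-1}L_{x-1}'$, it reads
$$i[H_x,L_x]=A_xL_x-\kappa L_x',\qquad i[H_{x+1},L_x]=\kappa L_x'-L_xA_{x+1}.$$
Therefore
$$\dot L_x=A_xL_x-L_xA_{x+1},\qquad \mathcal BL_x=\kappa L_x'+xA_xL_x-(x+1)L_xA_{x+1}. \tag{4.2}$$

**(b) Intertwiners** [21]. The operator $L$ intertwines the two coproducts of $U_q(sl_2)$, whose representations here are unitary. There is an operator $\mathsf R(u_1-u_2)$ on $V_m\otimes V_n$ such that
$$\mathsf R\,L^{(m)}(u_1)L^{(n)}(u_2)=L^{(n)}(u_2)L^{(m)}(u_1)\,\mathsf R .$$
On each irreducible component it is a constant isometry times at most $\min(m,n)$ factors $\phi_l^{\pm1}$, $l\ge2$. For real arguments it is thus unitary, with $\|\mathsf R'\|\le C\min(m,n)$. For $m=n$, $\mathsf R(0)$ is the flip.

**(c) Fusion** [22]. On $V_n\otimes V_n$ put
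$$\mathbb L(\theta,\epsilon)=\phi_n(\theta)^{-1}\,L^{(n)}_{\rm I}(\theta+\epsilon+i\eta/2)\,L^{(n)}_{\rm II}(\theta-i\eta/2).$$
At $\epsilon=0$ it fixes the unit singlet $s\propto\sum_l(-q)^l|l,n-l\rangle$, as one can check from (4.1). A $\theta$-independent $U_q(sl_2)$-isomorphism identifies the quotient by $s$ with $W=V_{n+1}\otimes V_{n-1}$. There $\mathbb L(\theta,0)$ acts as
$$\Lambda(\theta)=\phi_n(\theta)^{-1}L^{(n+1)}(\theta)L^{(n-1)}(\theta).$$
In particular, $\Lambda$ is unitary for real $\theta$.

### 4.2 Locality of the charges

For an interval $I$, let $M_I$ be the product of the $L_x$, ordered from left to right. A superscript $W$ indicates that $\Lambda$ is used. Set
$$\tau_I=-iM_I^{-1}M_I',\qquad\tilde\tau_I=-iM_I'M_I^{-1},\qquad\mathsf X_{n,I}=\mathcal E\tau_I/2\pi,$$
where $\mathcal E$ is the normalised auxiliary trace.

**Lemma 4.** *For real arguments, in operator norm and uniformly in $I$,*
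$$\tau_I,\ \tilde\tau_I=2\pi\mathsf X_{n,I}+O(n),\qquad\tau^W_I=2\pi(\mathsf X_{n+1,I}+\mathsf X_{n-1,I}-K_n|I|)+O(n).$$
*Moreover $\omega(\mathsf X_{n,I})=|I|\bar X_n+O(n)$, where $\bar X_n=[n]K_{n+1}/([2][n+1])$.*

*Proof.* Relation (b) holds for the products $M_I$. Differentiate it at $u_1=u_2$ for two copies of $V_n$. This shows that $\tau_I$ on one copy and $\tilde\tau_I$ on the other differ by at most $2\|\mathsf R'\|$. Tracing out one copy gives the first claim.

For $W$, let $M_\pm$ and $\tau_\pm$ refer to $V_{n\pm1}$. Then $\tau^W=M_-^{-1}\tau_+M_-+\tau_--2\pi K_n|I|$. Differentiating (b) gives $M_-^{-1}\tau_+M_-=\mathsf R^{-1}\tau_+\mathsf R+O(n)$, and the second claim follows from the first.

Finally, the normalised extension of $\omega$ to $V_n$ is invariant under $L$ and constant on each block (4.1). The block determinants give the mean. ∎

Note that $K_n-\bar X_{n+1}-\bar X_{n-1}=\bar\rho^{\rm t}_n$. Let $\omega_{\rm s}$ average over the chain only.

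**Lemma 5.** *(i) For real $\theta$ and $\delta_n=cn^{-3}$,*
$$\omega_{\rm s}\big(M^W_I(\theta-i\delta_n)^\dagger M^W_I(\theta-i\delta_n)\big)\le Ce^{-c|I|/n^4}.$$
*(ii) Let the auxiliary space be $V_n$ or $W$, with real spectral parameter. Let $Y$ act on it and on sites $x\le0$. Then $Y^{(r)}=M_{[1,r]}^{-1}YM_{[1,r]}$ satisfies*
$$\|Y^{(r)}-\mathcal EY^{(r)}\|_2\le\|Y\|\,e^{N-r/N}.$$

*Proof.* (i) By Lemma 4 and (2.1), a block of length $r_0=Cn^2$ has $\omega_{\rm s}(\tau^W)\le-cr_0/n$. On this block,
$$M^W(\theta-i\delta)=M^W(\theta)(1+\delta\tau^W)+O(\delta^2r_0^2).$$
For $\delta=\delta_n$ it follows that $\omega_{\rm s}(M^\dagger M)\le1-c\delta_nr_0/n$, as an operator on $W$. Now average over successive blocks, starting from the left.

(ii) First let $Y\in\mathrm{End}\,V_n$, not necessarily commuting with $S^3$. The bijection $Y\mapsto(1\otimes Y)s$ sends $1$ to $s$. Let $\mathbb M$ be the product of the $\mathbb L_x(\theta,0)$. From $\mathbb Ms=s$ we get
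$$\mathbb M^{-1}(1\otimes Y)s=(1\otimes M^{-1}YM)s,$$
with $M$ evaluated at $u=\theta-i\eta/2$. So conjugation on $\mathrm{End}\,V_n/\mathbb C1$ is similar to $M^W(\theta)^{-1}$, through a matrix independent of $r$.

Since $M^W(\theta+i\delta_n)^{-1}=M^W(\theta-i\delta_n)^\dagger$, part (i) applies. On the line $\mathrm{Im}\,u=\delta_n-\eta/2$, the entries of $Y^{(r)}-\mathcal EY^{(r)}$ have $L^2$ norm at most $C_n\|Y\|e^{-cr/n^4}$. Taking adjoints gives the same bound on the mirror line. Here adjoints cost a factor at most $e^{Cn}$, because an entry changes $S^3$ by at most $2n$. By the maximum principle the bound holds for real $u$.

It remains to control $C_n$. The squared norm of these entries is a matrix element of $\Phi^r(1)$, where $\Phi(Z)=\omega_{\rm s}(\mathcal S^\dagger Z\mathcal S)$ and $\mathcal S$ is one-site conjugation on the quotient. The map $\Phi$ is positive, so its spectral radius is at most $e^{-c/n^4}$. Its dimension $d$ and a bound $B\ge1$ on its norm are polynomial in $n$. Schur triangularisation gives
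$$\|\Phi^r\|\le d\,(2Br)^d\,e^{-c(r-d)/n^4}\le e^{N-r/N}.$$

A general $Y$ is a sum of matrix units whose coefficients have norm at most $\|Y\|$ and commute with $M_{[1,r]}$. This proves (ii) for $V_n$.

For $W$, conjugate first by $M_+$ on $[1,2r]$. Up to the stated error, the result acts only on $V_{n-1}$ and on sites $x\le r$. Conjugation by $M_-$ on $(r,2r]$ then removes the dependence on $V_{n-1}$. Auxiliary weights cost at most $e^{Cn}$, which is absorbed in $N$. ∎

Further conjugation does not change $\mathcal EY^{(r)}$. Therefore $Y^{(r)}$ converges to a chain operator
$$Y^{(\infty)}=\mathcal EY+\sum_{r\ge1}\big(\mathcal EY^{(r)}-\mathcal EY^{(r-1)}\big).$$
If $Y(\theta)$ is supported near the origin with bounded derivatives, Lemma 1 shows that $Y^{(\infty)}$ is a smooth field. With $\mathsf t_x=-iL_x^{-1}L_x'$, define
$$X_n=\frac1{2\pi}\,\mathsf t_0^{(\infty)},\qquad j^{X_n}=\frac{-i}{2\pi}\,(L_0^{-1}A_0'L_0)^{(\infty)}.$$
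The same formulas for $W$, with the opposite sign, define $\rho^{\rm t}_n$ and $j^{\rm t}_n$.

The operator $\tau_I$ is the sum of the $\mathsf t_x$, each conjugated up to the right end of $I$. Thus $\mathsf X_{n,I}-\sum_{x\in I}X_{n,x}$ is bounded in $L^2$. Lemma 4 then gives
$$\omega(X_n)=\bar X_n,\qquad\rho^{\rm t}_n\simeq K_n-X_{n+1}-X_{n-1},\qquad X_0=0. \tag{4.3}$$
Since $L^{(1)}(0)$ is the flip, (4.1) also gives $2\pi\kappa X_1(0)=\Delta/4-H_1$.

For $a=X_n$ or $\rho^{\rm t}_n$, with the currents just defined,
$$\dot a_x=j_x-j_{x+1},\qquad\mathcal Ba_x=\kappa a_x'+xj_x-(x+1)j_{x+1}. \tag{4.4}$$
Indeed, (4.2) gives on the interval $[x,y)$
$$\mathcal B\tau=\kappa\tau'-ixM^{-1}A_x'M+iyA_y'+y[A_y,\tau].$$
Subtract the same formula for $[x+1,y)$, apply $\mathcal E$, and let $y\to\infty$. The commutator vanishes by Lemma 5. The first relation in (4.4) is proved in the same way.

Because $\omega\circ\mathcal B=0$, the mean of (4.4) yields
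$$\omega(j^{\rm t}_n)=\kappa\,\partial_\theta\bar\rho^{\rm t}_n=v_n\bar\rho^{\rm t}_n. \tag{4.5}$$

### 4.3 The density of holes

Identify $s^\perp$ with $W$, normalising the isomorphism in (c) to be isometric on the triplet. The first-order expansion of $\mathbb L$ in $\epsilon$ contains the block operator
$$\mathbb T=\begin{pmatrix}1&\beta&d\\0&\Lambda&\gamma\\0&0&1\end{pmatrix}.$$
Its upper left corner is $\mathbb L(\theta,0)$, and $(d,\gamma)$ are the components of $\partial_\epsilon\mathbb L\,s$.

By covariance, $\mathbb L$ and $\mathbb L^\dagger$ map the doublet $s\otimes\mathbb C^2$ into doublets. These occur only in (singlet $\oplus$ triplet) $\otimes\,\mathbb C^2$. So $\beta$ and $\gamma$ involve only the triplet of $W$, and they are bounded uniformly in $n$ near the real axis.

The operator $\mathbb T$ satisfies (a). Its matrix $A$ has diagonal blocks $0,A,0$ and blocks $\bar\alpha,\alpha$ just above the diagonal. Equation (4.2) gives
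$$\dot\beta_x=\bar\alpha_x\Lambda_x-\bar\alpha_{x+1}-\beta_xA_{x+1},\qquad\dot\gamma_x=A_x\gamma_x+\alpha_x-\Lambda_x\alpha_{x+1}. \tag{4.6}$$
Define the row
$$w_y=\sum_{x\in\mathbb Z}\beta_xP_{xy},\qquad P_{xy}=\begin{cases}\Lambda_{x+1}\cdots\Lambda_{y-1},&x<y,\\ \Lambda_x^{-1}\cdots\Lambda_y^{-1},&x\ge y.\end{cases}$$
On the real axis each term is bounded, since $\Lambda$ is unitary. To estimate a Fourier coefficient in $L^2$, move the contour to $\mathrm{Im}\,\theta=-\delta_n$ if $x<y$, and to $+\delta_n$ otherwise. Lemmas 5(i) and 1(ii) show that $w$ is a generalised field.

We have $P_{x,y+1}=P_{xy}\Lambda_y$, $\Lambda_xP_{xy}=P_{x-1,y}$ and $\dot P_{xy}=A_{x+1}P_{xy}-P_{xy}A_y$. The terms in $\bar\alpha$ therefore telescope, and
$$w_{y+1}=w_y\Lambda_y,\qquad\dot w_y=-w_yA_y. \tag{4.7}$$
By (4.6) and (4.7), the generalised fields
$$\rho^{\rm h}_n=\frac i{2\pi}\,w_0\gamma_0,\qquad j^{\rm h}_n=\frac i{2\pi}\,w_0\alpha_0$$
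obey a continuity equation.

**Lemma 6.** *$\hat\rho^{\rm h}_n(k)\simeq\hat K_n(k)-2\cosh(k\eta)\,\hat X_n(k)$. In particular, $\omega(\rho^{\rm h}_n)=(1-\vartheta_n)\bar\rho^{\rm t}_n$.*

*Proof.* Add the upper right entries of $\prod_{x\in I}\mathbb T_x$ and of its inverse. With $\mathbb M$ the product of the $\mathbb L_x(\theta,\epsilon)$, this gives
$$\sum_{x,y\in I}\beta_xP_{xy}\gamma_y=\partial_\epsilon\langle s|\mathbb M+\mathbb M^{-1}|s\rangle\big|_{\epsilon=0}.$$
From $\mathbb Ms=s$ we get $\partial_\epsilon\mathbb M\,s=i\tilde\tau_{\rm I}\,s$. Differentiating $\mathbb Ms=s$ in $\theta$ then gives $\partial_\epsilon\mathbb M^{-1}s=i(\tau_{\rm II}-2\pi K_n|I|)s$.

Here $\tilde\tau_{\rm I}$ and $\tau_{\rm II}$ are evaluated at $\theta+i\eta/2$ and $\theta-i\eta/2$. In a Fourier coefficient, moving them to the real axis produces the factors $e^{\mp k\eta}$. Lemma 4 now shows that the two sides of the claim, summed over $I$, differ by an operator bounded in $L^2$. The mean follows from (4.3). ∎

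### 4.4 An exact relation between holes and states

**Proposition 7.** *There is a generalised field $o_n$ such that, with all factors at the same rapidity,*
$$j^{\rm h}_{n,1}\,\rho^{\rm t}_n-\rho^{\rm h}_n\,j^{\rm t}_n\simeq\dot o_n. \tag{4.8}$$

*Proof.* We drop the index $n$. Fix a site $x_0<0$, and put
$$M_y=M^W_{[x_0,y)},\qquad\varphi_y=\sum_{x_0\le x<y}\rho^{\rm t}_x .$$
By (4.2) and (4.6),
$$\partial_t(M_0\gamma_0)=A_{x_0}M_0\gamma_0+M_0\alpha_0-M_1\alpha_1 .$$
Differentiate in $\theta$ and multiply on the left by $w_{x_0}=w_yM_y^{-1}$. Write $\mathcal D_y\psi=M_y^{-1}(M_y\psi)'$. Using (4.7),
$$\partial_t(w_0\mathcal D_0\gamma_0)=w_0\mathcal D_0\alpha_0-w_1\mathcal D_1\alpha_1+w_0\,M_0^{-1}A_{x_0}'M_0\,\gamma_0. \tag{4.9}$$

For $\psi=\gamma_y$ or $\alpha_y$, decompose $\mathcal D_y\psi=\mathcal Z_y\psi-2\pi i\,\psi\,\varphi_y$. Explicitly,
$$\mathcal Z_y\psi=\psi'+i\sum_{x_0\le x<y}\big(\mathsf t_x^{[y]}\,\psi-\psi\,\mathsf t_x^{[\infty]}\big),$$
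where $\mathsf t^{[y]}_x$ is the operator $\mathsf t_x$ of $W$, conjugated through the sites $(x,y)$.

For $x<y-1$, Lemma 5 shows that both $\mathsf t_x^{[y]}$ and $\mathsf t_x^{[\infty]}$ are within $e^{N-(y-x)/N}$ of $\mathcal E\mathsf t_x^{[y-1]}$. This last operator acts only on sites to the left of $y-1$, so it commutes with $\psi$. Expanding $\mathsf t_x^{[\infty]}$ in its local pieces, Lemma 1(i) applies. Thus $\mathcal Z_y\psi$ converges to a smooth field as $x_0\to-\infty$.

The same argument shows that the last term of (4.9) equals $-4\pi^2\rho^{\rm h}j^{\rm t}_{x_0}+o(1)$. Substitute into (4.9) the relations
$$w\mathcal D\gamma=w\mathcal Z\gamma-4\pi^2\rho^{\rm h}\varphi,\qquad w\mathcal D\alpha=w\mathcal Z\alpha-4\pi^2j^{\rm h}\varphi,$$
together with $\dot\varphi_0=j^{\rm t}_{x_0}-j^{\rm t}_0$ and $\varphi_1-\varphi_0=\rho^{\rm t}$. All terms containing $\varphi_0$ or $j^{\rm t}_{x_0}$ cancel. In the limit,
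$$4\pi^2\big(j^{\rm h}_1\rho^{\rm t}-\rho^{\rm h}j^{\rm t}\big)=\partial_t(w_0\mathcal Z_0\gamma_0)-w_0\mathcal Z_0\alpha_0+w_1\mathcal Z_1\alpha_1 .$$
This is (4.8). ∎

## 5 Euler scale

### 5.1 Normal modes and their currents

Define
$$\nu_n=\Pi\big((1-\vartheta_n)\rho^{\rm t}_n-\rho^{\rm h}_n\big),\qquad\nu_n[f]=\int f(\theta)\,\nu_n(\theta)\,d\theta .$$
By (4.3) and Lemma 6, in $\mathcal H$,
$$\hat\nu_n=2\cosh(k\eta)\,\hat X_n-(1-\vartheta_n)(\hat X_{n+1}+\hat X_{n-1}). \tag{5.1}$$

Take the mean of (4.8). A wedge has mean zero, so (4.5) gives $\omega(j^{\rm h}_n)=v_n\,\omega(\rho^{\rm h}_n)$. Now expand the four operators in (4.8) about their means. Up to time derivatives and gradients, the linear terms add up to $-\bar\rho^{\rm t}_n(j^{\nu_n}-v_n\nu_n)$. The quadratic term is $\Omega(\delta\rho^{\rm h}_n,\delta\rho^{\rm t}_n)$, which (3.5) reduces to $-\Omega(\nu_n,\delta\rho^{\rm t}_n)$.

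For every smooth $f$ we thus have, in $\mathcal H$,
$$j^{\nu_n[f]}=\nu_n[v_nf]-\int\frac{f(\theta)}{\bar\rho^{\rm t}_n(\theta)}\,\Omega\big(\nu_n(\theta),\delta\rho^{\rm t}_n(\theta)\big)\,d\theta+\dot o_n[f]. \tag{5.2}$$
Here $o_n$ is a new generalised field; the division is allowed by (2.1). The integral is an absolutely convergent sum of wedges of Fourier coefficients.

The last two terms of (5.2) are limits of time derivatives. They are therefore orthogonal to every conserved element of $\mathcal H$, which is why we need no completeness assumption.

### 5.2 Static covariance

**Proposition 8.** *For smooth $f,g$,*
$$\langle\nu_n[f],\nu_m[g]\rangle=\delta_{nm}\int\chi_n\bar fg\,d\theta .$$
*Each density in (2.3), with $n_\downarrow$ included when $\mu>0$, equals $\sum_n\nu_n[h_n^{\rm dr}]$ in $\mathcal H$.*

*Proof. Orthogonality.* Let $a=\delta X_m(u)$ and $b=\delta X_l(u')$. Sum the identity $\omega(\mathcal B(ab_x))=0$ over $x$. By (4.4), the terms containing $j^b$ telescope, and
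$$\kappa(\partial_u+\partial_{u'})\langle a,b\rangle=\langle j^a,b\rangle=\langle a,j^b\rangle,$$
the second equality following by symmetry. By (5.1), the same holds for the distribution $C(\theta,\theta')=\langle\nu_n(\theta),\nu_m(\theta')\rangle$. With (5.2),
$$\kappa(\partial_\theta+\partial_{\theta'})C=v_n(\theta)\,C=v_m(\theta')\,C .$$
The first equality gives $C=\bar\rho^{\rm t}_n(\theta)F(\theta-\theta')$ for some distribution $F$.

If $\sigma\in\mathrm{supp}\,F$, the second equality gives $v_n(\theta)=v_m(\theta-\sigma)$ for all $\theta$. Then $\bar\rho^{\rm t}_n(\theta)$ is proportional to $\bar\rho^{\rm t}_m(\theta-\sigma)$. The Fourier coefficients of $\bar\rho^{\rm t}_n$ are positive and decay like $q^{n|k|}$, so $n=m$ and $\sigma=0$. Since $v_n$ is not constant, the second equality also excludes derivatives of the delta function. Hence
$$C=\delta_{nm}\,c_n\,\bar\rho^{\rm t}_n(\theta)\,\delta(\theta-\theta')$$
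for some constants $c_n$.

*Expansion for $\mu>0$.* Formula (4.1) shows that $\mathsf t_0=2n_\downarrow+O(q^{n+1-l})$ on the block labelled $l$. This block has normalised weight $O(e^{-2\mu l})$. Conjugation through the sites $x>0$ preserves $L^2$ norms and fixes $n_\downarrow$. So $\|X_n-n_\downarrow/\pi\|_2\le Ce^{-cn}$, and by (3.1), $X_n\to n_\downarrow/\pi$ in $\mathfrak A$.

Summation by parts in (5.1) gives, for $J\ge m$,
$$\hat X_m=\sum_{n\le J}\pi\hat G_{mn}\,\hat\nu_n+\tilde y_m\big(y_J\hat X_{J+1}-y_{J+1}\hat X_J\big).$$
The remainder tends to zero, because $y_J$ and $\hat X_J$ both converge. This is the expansion of $X_m$.

*Normalisation.* Put $\zeta_n=\partial_\mu\log[n+1]$. Differentiating the logarithm of $[n][n+2]=[n+1]^2-1$ shows that $\zeta_n$ solves (2.2) at $k=0$. Also $\zeta_0=0$ and $\zeta_1=\tanh\mu=\lim_my_m(0)$. Thus $\pi\hat G_{mn}(0)\to\zeta_n/(1-\vartheta_n)$ as $m\to\infty$.

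It follows that $n_\downarrow=\lim_m\pi\hat X_m(0)$ lies in the closed span of the modes, and that
$$\langle n_\downarrow,\nu_n(\theta)\rangle=c_n\bar\rho^{\rm t}_n\,\zeta_n/(1-\vartheta_n).$$
On the other hand, the local pieces of $X_m$ do not depend on $\mu$, and their decay is locally uniform in $\mu$. So $\langle n_\downarrow,X_m\rangle=-\frac12\partial_\mu\bar X_m$. With Lemma 6, this gives
$$\langle n_\downarrow,\nu_n(\theta)\rangle=-\tfrac12\bar\rho^{\rm t}_n\,\partial_\mu\vartheta_n=\bar\rho^{\rm t}_n\vartheta_n\zeta_n .$$
Comparing the two expressions yields $c_n=\vartheta_n(1-\vartheta_n)$, and also the expansion of $n_\downarrow$.

*The case $\mu=0$.* The same uniform decay makes all inner products among the $\hat X_m(k)$ continuous in $\mu$. The normalisation and the expansion coefficients therefore pass to the limit. So does Parseval's equality for $\hat X_m(k)$, by dominated convergence, since $\hat G_{mn}(k)$ is bounded in $n$ and $\chi_n\le C/n^2$. ∎

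In particular, (4.3) gives in $\mathcal H$
$$\delta\rho^{\rm t}_n(\theta)=\sum_m\int T^{\rm dr}_{nm}(\theta-\theta')\,\nu_m(\theta')\,d\theta'. \tag{5.3}$$

## 6 Diffusive scale

*Proof of the theorem.* Let $\mathcal K_0$ be the span of the $\nu_n[f]$. By (5.2) and Proposition 8, the hypotheses of Proposition 3 hold, with $\lambda=(n,\theta)$ and $d\chi=\chi_n\,d\theta$.

Let $a$ be as in the theorem, and write $h_n=h^{\rm dr}_{a,n}$. Each derivative of $h_n$ is polynomially bounded in $n$. In addition, one of two things is exponentially small in $n$:

- If $\mu=0$, then $h_n$ has no constant Fourier mode. The bound $y_n\le q^{n|k|}$ shows that $h_n$ and each of its derivatives are $O(q^n)$.
- If $\mu>0$, then $\|\hat\nu_n(k)\|_2\le Ce^{-\mu n}$, by Proposition 8 and because $\nu_n$ is canonical. By (3.1), $|\hat\nu_n(k)|_p\le Ce^{-cn}(1+|k|)^C$.

In both cases, for every $p$,
$$|\nu_n[h_n]|_p+|\nu_n[v_nh_n]|_p+\sum_{k,k'}|\hat f^a_n(-k-k')|\;|\hat\nu_n(k)|_p\;|\delta\hat\rho^{\rm t}_n(k')|_p\le Ce^{-cn}. \tag{6.1}$$
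So $\sum_n\nu_n[h_n]$ converges in $\mathfrak A$, and its sum differs from $\delta a$ by a gradient. Up to one time derivative, we may obtain $j^a$ by summing (5.2) over $n$.

Now consider the terms $o_n[h_n]$. They are polynomially bounded in $n$. Their time derivatives are $O(e^{-cn})$ in $\mathcal H$, since all other terms of (5.2) are. Their total contribution to $\int_0^tj^a$ is therefore at most
$$C\sum_n\min\big(n^C,\,te^{-cn}\big)=O\big((\log t)^{C'}\big).$$
We arrive at
$$\int_0^tj^a(s)\,ds=t\sum_n\nu_n[v_nh_n]-\int_0^t\Omega^a(s)\,ds+O\big((\log t)^{C'}\big), \tag{6.2}$$
where
$$\Omega^a=\sum_n\int f^a_n(\theta)\,\Omega\big(\nu_n(\theta),\delta\rho^{\rm t}_n(\theta)\big)\,d\theta .$$

The first term of (6.2) is conserved, and it is exactly orthogonal to the other two. By Proposition 8 it gives $\mathsf D_{ab}t^2$.

The operator $\Omega^a$ is a series of wedges. By (3.4) and (6.1), its time integral is $O(\sqrt t)$, and the limit in Proposition 3 may be taken term by term. The logarithmic error thus contributes $o(t)$ to (2.4).

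By (5.3), the tensor $\sum_n\int f_n^a\,\nu_n\otimes\delta\rho^{\rm t}_n\,d\theta$ has kernel $f^a_n(\theta)\,T^{\rm dr}_{nm}(\theta-\theta')$. It is square integrable by (6.1). Since $T^{\rm dr}$ is symmetric, its antisymmetrisation is
$$T^{\rm dr}_{nm}(\theta-\theta')\big(f^a_n(\theta)-f^a_m(\theta')\big).$$
Proposition 3 now gives (2.5). ∎

## 7 Applications

*Energy.* We have $G_{1n}=\bar\rho^{\rm t}_n$, so $f_n=-2\pi\kappa$ is constant for the energy and (2.5) vanishes. This agrees with the fact that the energy current $J_E=-\kappa Q_3$ is conserved. The dressed eigenvalue of $J_E$ is $v_n$ times that of the energy. Hence (2.4) holds for the energy at $\mu=0$ as well.

*The first higher charge.* For $J_E$, viewed as a conserved density, $f_n=-2\pi\kappa v_n$. At every magnetisation,
$$\mathfrak L_{J_EJ_E}=2\pi^2\kappa^2\sum_{n,m}\iint d\theta\,d\theta'\,\chi_n(\theta)\chi_m(\theta')\,|v_n(\theta)-v_m(\theta')|^3\,T^{\rm dr}_{nm}(\theta-\theta')^2 .$$

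*Spin.* For $\mu>0$, the Onsager coefficient of the spin is (2.5) with
$$f_n=\frac{\partial_\mu\log[n+1]}{(1-\vartheta_n)\,\bar\rho^{\rm t}_n}.$$

The last two coefficients are finite by the theorem. They are also strictly positive. Indeed, for $n=1$ and $m=2$, each factor of the non-negative integrand is an analytic function that does not vanish identically, or the modulus of one.

## 8 Summary and outlook

We have derived the GHD Onsager matrix from the Heisenberg dynamics of the easy-axis XXZ chain. Equation (6.2) explains why the quadratic charges give the whole answer. Up to a polylogarithmic error, the integrated current has no part other than a conserved charge and a bilinear in conservation laws.

Our theorem leaves out the spin at half filling, finite temperature, and $|\Delta|\le1$. It also does not show that the Green–Kubo integral converges without a Cesàro mean.

The algebra behind Proposition 7 does not depend on the state. The main steps towards finite temperature are therefore to prove the locality estimate of Lemma 5 and the static covariance of Proposition 8 in Gibbs states.
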